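\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\om}{\Omega}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Isoperimetric Bounds for Neumann Eigenvalues of Every Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\renewcommand{\thefootnote}{}
\footnotetext{Key words and phrases: Isoperimetric inequalities, Neumann eigenvalues, P\'olya's conjecture, Kr\"oger's inequality, counting function.}

\begin{abstract}
The Neumann eigenvalues of every domain of finite volume in $\R^n$ are shown to satisfy the upper bound conjectured by P\'olya up to the factor $1+\frac{4}{3(n+1)}$. For the counting function, this replaces Kr\"oger's constant $2/(n+2)$ by a constant larger than $1/2$ in all dimensions, and by $9/13$ in the plane. The conjecture itself is proved for the first $(n/32)^{n/2}$ eigenvalues.
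\end{abstract}

\section{Introduction and the main results}

Let $\om\subset\R^n$, $n\geq2$, be an open set of finite volume $|\om|$, and put
\[
\mu_k(\om)=\inf_{\substack{V\subset H^1(\om)\\ \dim V=k+1}}\ \max_{u\in V\setminus\{0\}}\frac{\int_\om|\nabla u|^2}{\int_\om|u|^2},\qquad k=0,1,2,\dots .
\]
For a bounded Lipschitz domain these are the Neumann eigenvalues
\[
0=\mu_0<\mu_1\leq\mu_2\leq\cdots\nearrow\infty
\]
of the Laplacian. We ask how large $\mu_k$ can be when only the volume is known.

Questions of this kind are well understood for eigenvalues of lower order. Szeg\H{o} \cite{sz} and Weinberger \cite{w} showed that the ball maximizes $\mu_1$, and Brock \cite{b} found the sharp bound for the harmonic mean of the first $n$ nonzero Steklov eigenvalues. Fang and Xia \cite{fx} obtained sharp bounds for the first $n$ nonzero eigenvalues of closed hypersurfaces, of the Wentzell problem and of two fourth order Steklov problems. More recently, He, Li and Tang \cite{hlt} proved the Ashbaugh--Benguria conjecture on $\sum_{i=1}^n1/\mu_i$, completing the work of Xia and Wang \cite{xw}, and Zhang, Tang and Li \cite{ztl} settled Henrot's problem on the product of the first $n$ Steklov eigenvalues. The trial functions in this line of work are modelled on the $n$ coordinate functions, which are the first eigenfunctions of the ball. They give no access to eigenvalues of order higher than $n$.

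For eigenvalues of arbitrary order, the expected answer is P\'olya's conjecture \cite{p1}:
\begin{equation}\label{polya}
\mu_k(\om)\leq\Lambda_k(\om):=4\pi^2\left(\frac{k}{\omega_n|\om|}\right)^{2/n},\qquad k\geq1,
\end{equation}
where $\omega_n$ is the volume of the unit ball. An equivalent form is $N(\lambda)\geq W(\lambda)$ for all $\lambda>0$, where
\[
N(\lambda)=\#\{k\geq0:\ \mu_k<\lambda\},\qquad W(\lambda)=\frac{\omega_n|\om|\lambda^{n/2}}{(2\pi)^n}.
\]
By Weyl's law the constant cannot be improved. The conjecture is known for special domains, among them tiling domains \cite{p2,ke} and the disk \cite{flps}. For general domains it is known when $k=1$, and when $k=2$ by a theorem of Bucur and Henrot \cite{bh}. In 1992 Kr\"oger \cite{kr} proved, for all $k$ and all domains, that
\begin{equation}\label{kroger}
\mu_k\leq\left(\frac{n+2}{2}\right)^{2/n}\Lambda_k,\qquad\text{that is,}\qquad N(\lambda)\geq\frac{2}{n+2}\,W(\lambda).
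\end{equation}
His underlying inequality for sums of eigenvalues has been refined, see for instance \cite{flp,gjl}. To our knowledge, however, the constant in (\ref{kroger}) has not been improved uniformly in $k$ and $\om$. For convex plane domains, Filonov \cite{f} lowered the bound $\mu_k|\om|\leq8\pi k$ to $\mu_k|\om|\leq2\sqrt3\,j_{0,1}^2k\approx20.03\,k$.

The first theorem improves (\ref{kroger}) in every dimension and gives P\'olya's inequality for the counting function up to a factor independent of the dimension.

\begin{theorem}\label{th1}
Let $\om\subset\R^n$, $n\geq2$, be an open set of finite volume and let $\theta_n=1+\frac{4}{3(n+1)}$. Then
\begin{equation}\label{main}
\mu_k(\om)\leq\theta_n\,\Lambda_k(\om)\qquad\text{for all }k\geq1,
\end{equation}
and
\begin{equation}\label{main2}
N(\lambda)\geq\theta_n^{-n/2}\,W(\lambda)>\frac12\,W(\lambda)\qquad\text{for all }\lambda>0.
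\end{equation}
\end{theorem}

In the plane, (\ref{main}) reads
\[
\mu_k(\om)\,|\om|\leq\frac{52}{9}\,\pi k\approx18.15\,k.
\]
This removes more than half of the gap between Kr\"oger's $8\pi k$ and P\'olya's $4\pi k$, and it is new even for convex domains. The table compares the lower bounds for $N/W$.
\[
\begin{array}{c|ccccc}
n&2&3&4&10&n\to\infty\\ \hline
(\ref{kroger})&0.5&0.4&0.33&0.16&0\\
(\ref{main2})&0.69&0.64&0.62&0.56&e^{-2/3}\approx0.51
\end{array}
\]

Theorem \ref{th1} does not settle (\ref{polya}). In high dimensions, however, the same method yields the conjecture without any loss for a superexponential number of eigenvalues.

\begin{theorem}\label{th2}
Let $\om\subset\R^n$ be an open set of finite volume. Then $\mu_k(\om)<\Lambda_k(\om)$ whenever $1\leq k\leq(n/32)^{n/2}$.
\end{theorem}

For example, every domain in $\R^{64}$ satisfies (\ref{polya}) for $k\leq2^{32}$. The theorem says nothing when $n<32$.

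The proofs use no orthogonality conditions. Following Kr\"oger, we take plane waves as trial functions. His argument uses the quadratic form $\int_\om(\lambda|u|^2-|\nabla u|^2)$ only on single plane waves. We regard this form as an operator on their superpositions and count its positive eigenvalues by comparing its trace with its Hilbert--Schmidt norm. Both quantities are controlled by the volume.

Two of the tools are borrowed. Estimating rank or inertia from the first two moments is a standard device of linear algebra (see \cite{a}), and it is close in spirit to Montgomery's count of the simple zeros of the zeta function \cite{m}. Lemma \ref{l2} uses the triangle inequality for symmetric differences to constrain a Fourier transform, as is done for Gaussian space in \cite{kko}.

\section{A Proof of Theorem \ref{th1}}

Both theorems are invariant under dilations, so we may work at one convenient spectral level. Throughout,
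\[
R^2=\tfrac34(n+1),\qquad \tau=R^2+1=\theta_nR^2,\qquad B=\{\xi\in\R^n:|\xi|<R\},
\]
and
\[
a(\xi)=\tau-|\xi|^2,\qquad w=\frac{|\om|\,|B|}{(2\pi)^n}=\theta_n^{-n/2}\,W(\tau).
\]
Note that $a\geq1$ on $B$. Let $\widehat{1_\om}(\zeta)=\int_\om e^{-ix\cdot\zeta}dx$. By Plancherel's theorem,
\[
d\nu(\zeta)=\frac{|\widehat{1_\om}(\zeta)|^2}{(2\pi)^n|\om|}\,d\zeta
\]
is a probability measure on $\R^n$. We also define a radial function, independent of $\om$, by
\begin{equation}\label{psi}
\psi(\zeta)=\frac1{|B|}\int_{B\cap(B+\zeta)}\frac{\big(\tau-\xi\cdot(\xi-\zeta)\big)^2}{a(\xi)\,a(\xi-\zeta)}\,d\xi .
\end{equation}

\begin{lemma}\label{l1}
We have $N(\tau)\geq w\big/\!\int\psi\,d\nu$.
\end{lemma}

{\it Proof.} We use complex valued functions, which does not change the $\mu_k$. For $\varphi\in L^2(B)$ and $x\in\om$, put
\[
S\varphi(x)=(2\pi)^{-n/2}\int_B\frac{\varphi(\xi)}{\sqrt{a(\xi)}}\,e^{ix\cdot\xi}\,d\xi,\qquad S_j\varphi=\partial_j(S\varphi).
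\]
The operators $S,S_1,\dots,S_n:L^2(B)\to L^2(\om)$ have bounded kernels on the set $\om\times B$ of finite measure, so they are Hilbert--Schmidt. Hence
\[
K=\tau S^*S-\sum_{j=1}^nS_j^*S_j
\]
is a self-adjoint trace class operator on $L^2(B)$, and
\begin{equation}\label{form}
\langle K\varphi,\varphi\rangle=\int_\om\left(\tau|S\varphi|^2-|\nabla S\varphi|^2\right).
\end{equation}
Its trace is
\[
\tr K=\tau\|S\|_{HS}^2-\sum_{j=1}^n\|S_j\|_{HS}^2=\frac{|\om|}{(2\pi)^n}\int_B\frac{\tau-|\xi|^2}{a(\xi)}\,d\xi=w,
\]
and its kernel is
\[
K(\xi,\eta)=\frac1{(2\pi)^n}\,\frac{\tau-\xi\cdot\eta}{\sqrt{a(\xi)a(\eta)}}\,\widehat{1_\om}(\xi-\eta).
\]
Substituting $\zeta=\xi-\eta$, we find
\[
\tr K^2=\int_B\int_B|K(\xi,\eta)|^2\,d\xi\,d\eta=w\int\psi\,d\nu .
\]

By (\ref{form}), $S$ maps the span of any $d$ orthonormal eigenvectors of $K$ with positive eigenvalues injectively into $H^1(\om)$, and the Rayleigh quotient is less than $\tau$ on the image. Thus $\mu_{d-1}<\tau$. It follows that $K$ has at most $N(\tau)$ positive eigenvalues $\kappa_i$. We may assume $N(\tau)<\infty$, and then the Cauchy--Schwarz inequality gives
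\[
w=\tr K\leq\sum_{\kappa_i>0}\kappa_i\leq\left(N(\tau)\,\tr K^2\right)^{1/2}=\left(N(\tau)\,w\int\psi\,d\nu\right)^{1/2}.
\]
This is the assertion. \hfill$\Box$

\medskip
Since $\psi(0)=1$, it is natural to aim for $\int\psi\,d\nu\leq1$. The next lemma shows that we do not need $\psi\leq1$ pointwise. Put
\[
\Theta(t)=2e^{-t/5}-e^{-4t/5},\qquad t\geq0 .
\]
This function is positive, and its maximum is $3\cdot2^{-4/3}<6/5$.

\begin{lemma}\label{l2}
We have $\int\Theta(|\zeta|^2/4)\,d\nu(\zeta)\leq1$.
\end{lemma}

{\it Proof.} By Plancherel's theorem,
\[
\int(1-\cos x\cdot\zeta)\,d\nu(\zeta)=\frac{|\om\,\triangle\,(\om+x)|}{2|\om|}.
\]
The triangle inequality gives $|\om\,\triangle\,(\om+2x)|\leq2\,|\om\,\triangle\,(\om+x)|$. Therefore
\[
\int\big(2\cos x\cdot\zeta-\cos2x\cdot\zeta\big)\,d\nu(\zeta)\leq1\qquad\text{for all }x\in\R^n .
\]
Average over $x$ with respect to the centered Gaussian measure with covariance $\frac1{10}I$. The integrand becomes $2e^{-|\zeta|^2/20}-e^{-|\zeta|^2/5}=\Theta(|\zeta|^2/4)$. \hfill$\Box$

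\medskip
It remains to estimate the explicit function $\psi$. The following result is proved in Section 3.

\begin{proposition}\label{prop}
Let $n\geq2$ and $t=|\zeta|^2/4$. Then $\psi(\zeta)\leq\Theta(t)$. Moreover, $\psi(\zeta)\leq2/5$ if $t\geq21/4$.
\end{proposition}

{\it Proof of Theorem \ref{th1}.} Proposition \ref{prop} and Lemma \ref{l2} give $\int\psi\,d\nu\leq1$. By Lemma \ref{l1},
\[
N(\tau)\geq w=\theta_n^{-n/2}W(\tau).
\]
Applying this to the dilates of $\om$, we obtain the first inequality in (\ref{main2}) for every $\lambda>0$. The second holds because $\theta_n^{n/2}<e^{2/3}<2$. Finally, if $\lambda>\theta_n\Lambda_k$, then $N(\lambda)\geq\theta_n^{-n/2}W(\lambda)>k$. So $N(\lambda)\geq k+1$, that is, $\mu_k<\lambda$. This proves (\ref{main}). \hfill$\Box$

\medskip
{\bf Remark 2.1.} The integrand in (\ref{psi}) equals $\cosh^2d$, where $d$ is the hyperbolic distance between $\xi$ and $\xi-\zeta$ in the Klein model on the ball of radius $\sqrt\tau$. P\'olya's constant would correspond to taking $R=\sqrt\tau$, and then (\ref{psi}) diverges logarithmically for small $\zeta\neq0$. So the factor $\theta_n$, which we do not claim is optimal for the method, cannot be removed simply by enlarging $B$.

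\section{A Proof of Proposition \ref{prop}}

We first integrate along lines parallel to $\zeta$.

\begin{lemma}\label{l3}
Let $h,m>0$, $L=\sqrt{1+(h+m)^2}$ and $z=2hm$. Then
\begin{equation}\label{line}
\int_{-m}^m\frac{(L^2+h^2-x^2)^2\,dx}{\big(L^2-(x+h)^2\big)\big(L^2-(x-h)^2\big)}\leq2m+h\left(\frac9{10}+\frac54z+\frac98h^2\right).
\end{equation}
\end{lemma}

{\it Proof.} The denominator equals $((L-h)^2-x^2)((L+h)^2-x^2)$, and the numerator exceeds it by $4h^2L^2$. So the integrand is
\[
1+hL\left(\frac1{(L-h)^2-x^2}-\frac1{(L+h)^2-x^2}\right),
\]
and the integral is $2m+h\Phi$, where
\[
\Phi=\frac L{L-h}\ln\alpha-\frac L{L+h}\ln\beta,\qquad\alpha=\frac{L-h+m}{L-h-m},\qquad\beta=\frac{L+h+m}{L+h-m}.
\]
Put $E=L^2-h^2=1+z+m^2$. Since
\[
\frac\alpha\beta=\frac{L^2-(h-m)^2}{L^2-(h+m)^2}=1+2z,\qquad\frac L{L-h}=\frac{2h^2}E+\frac32-\frac{L-h}{2(L+h)},
\]
we have
\begin{equation}\label{Phi}
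\Phi=\left(\frac{2h^2}E+\frac32-\frac{L-h}{2(L+h)}\right)\ln(1+2z)+\frac{2Lh}E\ln\beta .
\end{equation}
Now
\[
1-\frac{m^2}{(L+h)^2}\geq1-\frac{m^2}E=\frac{1+z}E\geq\left(\frac{1+z}E\right)^2,
\]
and therefore
\[
\ln\beta\leq\sqrt\beta-\frac1{\sqrt\beta}=\frac{2m}{\sqrt{(L+h)^2-m^2}}\leq\frac{2mE}{(L+h)(1+z)} .
\]
Using also $\ln(1+2z)\geq2z/(1+z)$, we get
\[
\frac{2Lh}E\ln\beta\leq\left(1+\frac{L-h}{L+h}\right)\frac z{1+z}\leq\frac z{1+z}+\frac{L-h}{2(L+h)}\ln(1+2z).
\]
Inserting this into (\ref{Phi}) and using $E\geq1+z$ gives
\[
\Phi\leq\frac{2\ln(1+2z)}{1+z}\,h^2+g(z),\qquad g(z)=\frac32\ln(1+2z)+\frac z{1+z}.
\]
The function $g$ is concave, with $g(1)<2.15$ and $g'(1)=5/4$. Hence $g(z)\leq\frac9{10}+\frac54z$. For $s>0$ we have $\ln s\leq\ln\frac{32}9-1+\frac9{32}s\leq\frac9{32}(1+s)$. With $s=1+2z$, this shows that the coefficient of $h^2$ is at most $9/8$. \hfill$\Box$

\medskip
Write $|\zeta|=2h$, $t=h^2$ and $\sigma=\frac2{n+1}\in(0,\frac23]$. For $0<t<R^2$ define
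\[
I(h)=\int_0^h\left(\frac{R^2-s^2}{R^2-h^2}\right)^{(n-1)/2}ds,\qquad\rho(t)=\frac{I(h)}h\geq1 .
\]

\begin{lemma}\label{l4}
For $0<t<R^2$, the inequality
\begin{equation}\label{key}
\psi(\zeta)\leq\left(1+\frac54t\right)\frac{Z+\frac9{10}t}{Z+2t\rho(t)}
\end{equation}
holds both for $Z=\frac32$ and for $Z=\frac98+\frac1{12}t-\frac34\sigma t$.
\end{lemma}

{\it Proof.} Take $\zeta=(2h,0)\in\R\times\R^{n-1}$ and write $\xi=(x+h,y)$. The set $B\cap(B+\zeta)$ is described by
\[
y\in Y:=\{|y|^2<R^2-t\},\qquad|x|<m(y):=\sqrt{R^2-|y|^2}-h .
\]
For fixed $y$, the $x$-integral in (\ref{psi}) is the left side of (\ref{line}), with $L^2=\tau-|y|^2=1+(h+m)^2$.

The set $B\cap(B+\zeta)$ has the same volume as $B\cap\{|\xi_1|>h\}$, while $B\cap\{|\xi_1|<h\}$ has volume $2|Y|\,I(h)$. Denoting averages over $Y$ by $\langle\cdot\rangle$, we thus have
\[
|B|=|Y|\big(2\langle m\rangle+2h\rho\big).
\]
Apply Lemma \ref{l3} and multiply numerator and denominator by $h$. With $z=2hm$, this gives
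\[
\psi\leq\frac{\langle z\rangle+t\left(\frac9{10}+\frac54\langle z\rangle+\frac98t\right)}{\langle z\rangle+2t\rho}=\left(1+\frac54t\right)\frac{\langle z\rangle+\frac9{10}t}{\langle z\rangle+2t\rho}.
\]
The right side increases with $\langle z\rangle$, because $2\rho>\frac9{10}$. So it suffices to bound $\langle z\rangle$ by the two values of $Z$. We have $z+m^2=R^2-t-|y|^2$, whence
\[
\langle z+m^2\rangle=\frac2{n+1}(R^2-t)=\frac32-\sigma t .
\]
This gives $\langle z\rangle\leq\frac32$. The second bound follows by averaging $z\leq\frac1{12}t+\frac34(z+m^2)$, which is equivalent to $(h-3m)^2\geq0$. \hfill$\Box$

\medskip
We also need lower bounds for $\rho$. Differentiation gives
\begin{equation}\label{ode}
I'(h)=1+\frac{(n-1)h}{R^2-h^2}\,I(h).
\end{equation}
Comparing coefficients, we find $\rho(t)=1+\sum_{j\geq1}c_jt^j$ for $t<R^2$, where
\begin{equation}\label{rec}
c_1=\frac49(1-\sigma),\qquad c_j=\frac4{3(2j+1)}\cdot\frac{n+2j-2}{n+1}\,c_{j-1}\quad(j\geq2).
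\end{equation}
All the coefficients are positive. In particular,
\[
c_2=\frac{16}{135}(1-\sigma)\left(1+\frac\sigma2\right),\qquad c_3=\frac{64}{2835}(1-\sigma)\left(1+\frac\sigma2\right)\left(1+\frac{3\sigma}2\right).
\]
These two expressions are concave in $\sigma\in[0,\frac23]$, and their endpoint values show that
\begin{equation}\label{c23}
c_2\geq0.0525,\qquad c_3\geq0.02 .
\end{equation}

{\it Proof of Proposition \ref{prop}.} We have $\psi=1=\Theta$ at $t=0$, and $\psi=0$ for $t\geq R^2$. So assume $0<t<R^2$.

\smallskip
{\it Case 1: $t\leq3$.} With the second value of $Z$, inequality (\ref{key}) becomes
\[
\psi-1\leq t\,\frac{\frac54Z+\frac9{10}+\frac98t-2\rho}{Z+2t\rho}.
\]
By (\ref{rec}) and (\ref{c23}), the numerator of this fraction is at most
\[
\frac{49}{160}+\frac{49-7\sigma}{144}\,t-2c_2t^2-2c_3t^3\leq P(t):=0.307+0.341t-0.105t^2-0.04t^3,
\]
and the denominator is at least
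\[
\frac98+\left(\frac{25}{12}-\frac34\sigma\right)t+2c_1t^2+2c_2t^3\geq D(t):=1.125+1.58t+0.29t^2+0.1t^3.
\]
Hence $\psi-1\leq\ell$ at any $t$ where $\ell\geq0$ and $tP\leq\ell D$. We apply this to
\[
\ell_1=0.275t,\qquad\ell_2=0.075+0.1t,\qquad\ell_3=0.27-0.075t,\qquad\ell_4=0 .
\]
The inequality $tP\leq\ell_1D$ holds coefficient by coefficient. For $\ell_2$ and $\ell_3$ we use
\[
t^3\geq2st^2-s^2t,\qquad t^4\geq2s^2t^2-s^4,
\]
with $s=0.75$ and $s=1.4$ respectively:
\begin{align*}
\ell_2D-tP&=0.084375-0.076t-0.16125t^2+0.1415t^3+0.05t^4\\
&\geq0.068-0.156t+0.107t^2,\\
\ell_3D-tP&=0.30375+0.035225t-0.3812t^2+0.11025t^3+0.0325t^4\\
&\geq0.178-0.181t+0.054t^2.
\end{align*}
Both quadratics have negative discriminant, so both are positive. Finally, $P$ is concave on $[0,\infty)$ and $P(0)>0>P(2.4)$. Thus $tP\leq\ell_4D$ for $t\geq2.4$.

The function $\Theta$ is concave on $[0,3]$, because $e^{9/5}<8$. It takes the following values, rounded down.
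\[
\begin{array}{c|ccccc}
t&0&0.5&1.1&2.4&3\\ \hline
\Theta(t)-1&0&0.139&0.190&0.0909&0.006
\end{array}
\]
Comparing at the endpoints, we see that $\Theta-1$ is at least $\ell_1$ on $[0,0.5]$, at least $\ell_2$ on $[0.5,1.1]$, at least $\ell_3$ on $[1.1,2.4]$ and at least $\ell_4$ on $[2.4,3]$. Therefore $\psi\leq\Theta$ for $t\leq3$.

\smallskip
{\it Case 2: $t>3$.} Now $R^2>3$, so $n\geq4$ and $\sigma\leq\frac25$. Then $3c_1\geq0.8$, $9c_2\geq0.768$ and $27c_3\geq0.54$. By (\ref{rec}), $3c_j/c_{j-1}\geq4/(2j+1)$ for $j\geq2$. Hence
\[
\rho(3)\geq1+0.8+0.768+0.54\left(1+\frac49+\frac49\cdot\frac4{11}\right)>3.4 .
\]
For $3\leq t<R^2$, equation (\ref{ode}) gives
\[
\frac{d}{dt}\ln I(\sqrt t)\geq\frac{n-1}{2(R^2-t)}\geq\frac23 ,
\]
so that $t\rho(t)=\sqrt t\,I(\sqrt t)\geq3.4\sqrt{3t}\,e^{2(t-3)/3}$. From (\ref{key}) with $Z=\frac32$ we infer
\[
\psi\leq\chi(t):=\frac{(1+1.25t)(1.5+0.9t)}{6.8\sqrt{3t}}\,e^{-2(t-3)/3}.
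\]
We have $\chi(3)=19.95/20.4<1$ and, for $t\geq3$,
\[
(\ln\chi)'\leq\frac5{19}+\frac1{2t}-\frac23<-\frac15 .
\]
On the other hand, $e^{t/5}\Theta(t)=2-e^{-3t/5}$ is increasing, and $\Theta(3)>1$. Consequently
\[
\psi\leq\chi(t)\leq e^{-(t-3)/5}\leq\Theta(t).
\]
The last assertion of the proposition follows because $\chi$ is decreasing and $\chi(21/4)<0.39$. \hfill$\Box$

\section{A Proof of Theorem \ref{th2}}

When $\om$ is small, the measure $\nu$ cannot concentrate near the origin, and the decay of $\psi$ makes up for the factor lost in Theorem \ref{th1}.

\medskip
{\it Proof of Theorem \ref{th2}.} Let $1\leq k\leq(n/32)^{n/2}$. In particular, $n\geq32$. Dilate $\om$ so that $\Lambda_k=\tau$. Then $W(\tau)=k$ and
\[
\frac k2<w=\theta_n^{-n/2}k<k .
\]
Let $A=\{\zeta:|\zeta|^2\leq21\}$. Since $|\widehat{1_\om}|\leq|\om|$, we have
\[
\nu(A)\leq\frac{|\om|\,|A|}{(2\pi)^n}=w\left(\frac{28}{n+1}\right)^{n/2}\leq\left(\frac78\right)^{n/2}\leq\left(\frac78\right)^{16}<\frac18 .
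\]
By Proposition \ref{prop}, $\psi\leq\frac65$ on $A$ and $\psi\leq\frac25$ outside $A$. Thus
\[
\int\psi\,d\nu\leq\frac25+\frac45\,\nu(A)<\frac12 .
\]
Lemma \ref{l1} now gives $N(\tau)>2w>k$. Hence $\mu_k<\tau=\Lambda_k$. \hfill$\Box$

\medskip
{\bf Remark 4.1.} Lemma \ref{l1} requires no special form of the eigenfunctions of the ball, and this is why it reaches eigenvalues of every order. For the hypersurface, Steklov and Wentzell problems of \cite{fx}, the analogous operator involves the Fourier transform of the surface measure of $\partial\om$, to which Plancherel's theorem does not apply. We leave open whether the lower order inequalities of \cite{fx} have counterparts of every order with explicit constants comparable to those of Theorem \ref{th1}.

\end{document}
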